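\documentclass[12pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[pdfborder={0 0 0}]{hyperref}

\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\A{{\mathcal A}}
\def\B{{\mathcal B}}
\def\C{{\mathcal C}}
\def\D{{\mathcal D}}
\def\F{{\mathcal F}}
\def\H{{\mathcal H}}
\def\M{{\mathcal M}}
\def\N{{\mathcal N}}
\def\P{{\mathcal P}}
\def\Q{{\mathcal Q}}
\def\R{{\mathcal R}}
\def\mob{\text{\rm M\"ob}}
\def\id{{\rm id}}
\def\<{\langle}
\def\>{\rangle}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{Entropy and relative commutants\\ of half-sided modular inclusions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give an entropic criterion for a half-sided modular inclusion to contain local observables.

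To such an inclusion of hyperfinite factors we attach an entropy $h$, and we prove that the relative commutant is nontrivial whenever $h$ is finite. In the ergodic case, $h$ is finite if and only if the relative commutants form a diffeomorphism covariant net whose stress-energy tensor generates the translations, and then $6h$ is the central charge. In particular the entropy is quantized below $1/6$. Neither local observables nor M\"obius symmetry are assumed.
We also bound $h$ by an invariant of the larger algebra and the vacuum alone. It follows that a local algebra of a conformal net admits no half-sided modular inclusion with trivial relative commutant with respect to the vacuum. The criterion also applies to nonlocal M\"obius covariant nets and two-dimensional Borchers triples with logarithmic mutual information.
\end{abstract}

\section{Introduction}

A half-sided modular inclusion (HSMI) consists of two von Neumann algebras $\N\subset\M$ and a vector $\Omega$. By the theorems of Borchers and Wiesbrock \cite{Borchers,Wiesbrock,AZ}, these data produce translations with positive energy and a nested family of algebras $\M_a$, to be thought of as the observables of the half-lines $(a,\infty)$. Observables of a bounded interval must be sought in the relative commutant $\N'\cap\M$. If $\Omega$ is cyclic for it, the HSMI amounts to a strongly additive M\"obius covariant net \cite{GLW}. If it is merely nontrivial, one still obtains a net on a subspace \cite{BLM}.

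Longo, Tanimoto and Ueda \cite{LTU} stressed the problem of deciding when $\N'\cap\M$ is nontrivial, and they showed by free products that it can be trivial. More of these singular inclusions have since been obtained from warped convolutions \cite{LS} and twisted Araki--Woods algebras \cite{CL}. A tool for the positive direction has been lacking. The split property and nuclearity produce local observables for wedges in two dimensions \cite{BL,Lechner} and for the free product nets of \cite{LTU}, but an HSMI is never split. As far as we know, nontriviality has only been proved by exhibiting local operators.

We show that a different finiteness condition works. Let $I$ denote mutual information in the state $\Omega$, and put
\begin{equation}\label{eq:h}
 h(\N\subset\M)=\frac1{\log2}\,\sup_{\R}\bigl(I(\R:\M_1)-I(\R:\M_2)\bigr),
\end{equation}
where $\R$ runs over the finite dimensional subfactors of $\M'$. The modular flow moves $\M_1=\N$ onto $\M_2$, so this is an analogue of the conditional entropy of an increasing partition given its shift \cite{Rokhlin}; compare also \cite{CS}. Our results are the following.
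\begin{itemize}
\item If $\M$ is hyperfinite and $h(\N\subset\M)<\infty$, then $\N'\cap\M$ is nontrivial (Theorem \ref{th:nontrivial}).
\item If in addition the HSMI is ergodic, the relative commutants form a diffeomorphism covariant net, its stress-energy tensor generates the translations of $\M$, and its central charge equals $6h$. Hence for every ergodic HSMI of hyperfinite factors
\[
 6h\in\Bigl\{1-\frac6{m(m+1)}:m=3,4,\dots\Bigr\}\cup[1,\infty]
\]
(Theorem \ref{th:main}).
\item The entropy is at most a number $h(\M,\Omega)$ which does not refer to $\N$ (Theorem \ref{th:KS}). If that number is finite, no HSMI in $(\M,\Omega)$ is singular. This is the case for the local algebras of every conformal net.
\end{itemize}
The coefficient $c/6$ is familiar from entanglement entropy in conformal field theory \cite{HLW,CH}, and rigorous computations of mutual information in given nets are in \cite{LX,Xu}. We argue in the opposite direction, and obtain the local net and its symmetry from the entropy.

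The proof starts from the formula of Ceyhan and Faulkner \cite{CF}, conjectured by Wall \cite{Wall} (see also \cite{HL}), which expresses the derivative of relative entropy as a minimal energy. It implies that a small translation of $\N$ is implemented by a unitary in $\M$ which almost fixes $\Omega$. Such unitaries are relatives of the local implementers of \cite{BDoL}, but they are obtained here without the split property. They force the relative commutant to be nontrivial, and they induce an action of the piecewise M\"obius maps. A multiscale estimate extends this action to all diffeomorphisms. That diffeomorphisms might have a modular origin was proposed by Schroer and Wiesbrock \cite{SW}, and piecewise M\"obius maps were used by Carpi and Weiner \cite{CW} to prove uniqueness of the diffeomorphism symmetry.

Section \ref{prelim} collects the results we quote. Section \ref{entropy} introduces the two entropies and proves that the relative commutant is nontrivial. Section \ref{diffeo} constructs the diffeomorphism symmetry, and Section \ref{central} identifies the entropy with the central charge. Applications and limitations are discussed in Section \ref{applications}.

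\section{Preliminaries}\label{prelim}

Hilbert spaces are separable, inner products are linear in the second variable, and $\omega$ denotes the vector state of $\Omega$ on any algebra.

\subsection{Half-sided modular inclusions}\label{hsmi}

A {\bf half-sided modular inclusion} is a proper inclusion $\N\subset\M$ on $\H$, with a common cyclic and separating unit vector $\Omega$, such that $\Delta^{-it}\N\Delta^{it}\subset\N$ for $t\ge0$. Here $\Delta,J$ are the modular objects of $\M$. If the inclusion holds for $t\le0$ instead, one applies what follows to $J\N J\subset\M'$. We always take $\M$ to be a type III factor.

There is a unitary group $T(a)=e^{iaP}$ with $P\ge0$ and $P\Omega=0$ such that, with $\alpha_a=\Ad T(a)$, the algebras $\M_a=\alpha_a(\M)$ decrease in $a$ and $\M_1=\N$. The dilations $D(\lambda)=\Delta^{-i\log\lambda/2\pi}$ satisfy $D(\lambda)T(a)D(\lambda)^*=T(\lambda a)$, and $JT(a)J=T(-a)$ \cite{Borchers,Wiesbrock,AZ}. The HSMI is {\bf ergodic} if $\ker P=\CC\Omega$, in which case $\M$ is automatically a type III$_1$ factor. It is {\bf singular} if $\N'\cap\M=\CC1$. Put
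\[
 \C(a,b)=\M_a\cap\M_b'\quad(a<b),\qquad \C(a,\infty)=\bigvee_{b>a}\C(a,b).
\]

Suppose that the HSMI is ergodic and not singular. Then $\H_0=\overline{\C(a,b)\Omega}$ does not depend on $(a,b)$, and on $\H_0$ the net $\C$ extends to a local M\"obius covariant net on $S^1=\RR\cup\{\infty\}$. The representation $U$ of the M\"obius group $\mob$ extends the restrictions of $T$ and $D$, and $J$ acts as $x\mapsto-x$ \cite[Theorem 1.4]{GLW}, \cite[Lemma 5.1, Theorem 5.2]{BLM}. Since $\Omega$ is separating, we may identify an element of $\C(a,\infty)$ with its restriction to $\H_0$.

We write $I'$ for the interior of the complement of an interval $I$. Like every nontrivial local M\"obius covariant net, $\C$ is irreducible, consists of type III$_1$ factors, satisfies Haag duality $\C(I)'=\C(I')$, and is additive with respect to open coverings \cite{FJ,GLW}. We do not assume that it is strongly additive.

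If $I_1,I_2$ have disjoint closures, there is $\rho<1$, depending only on their cross ratio, such that unitaries $A\in\C(I_1)$, $B\in\C(I_2)$ satisfy
\begin{equation}\label{eq:cluster}
 |\omega(AB)-\omega(A)\omega(B)|\le\rho\,(1-|\omega(A)|^2)^{1/2}(1-|\omega(B)|^2)^{1/2}.
\end{equation}
Indeed, up to unitary factors $\Delta_{I_1'}^{1/4}\Delta_{I_2}^{-1/4}$ is $e^{-\ell L_0}$, where $\ell>0$ is the inner distance and $L_0$ the conformal Hamiltonian \cite[Section 3]{BDL}. Its norm on $\Omega^\perp$ is thus at most $e^{-\ell}$. One combines this with $\|\Delta_I^{1/4}x\Omega\|^2\le\|x\Omega\|\,\|x^*\Omega\|$ for $x\in\C(I)$.

\subsection{Conformal nets}\label{conformal}

A local M\"obius covariant net $\B$ is a {\bf conformal net} if $U$ extends to a strongly continuous projective representation $\pi$ of the orientation preserving diffeomorphisms of $S^1$ which acts covariantly, with $\pi(g)\in\B(I)$ whenever $g$ is the identity on $I'$. It then has a stress-energy tensor $\Theta$, with $e^{it\Theta(f)}=\pi(\exp tf)$ up to phases, $\Theta(1)=P$ and $\omega(\Theta(f))=0$ \cite{Carpi}. If the net is nontrivial, its central charge $c$ lies in $\{1-\frac6{m(m+1)}:m\ge3\}\cup[1,\infty)$ \cite{FQS}.

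For an increasing map $k$ we write $u_k=(k')^{-1/2}$. If $k$ is a compactly supported diffeomorphism of $\RR$, then $\pi(k)^*\Omega$ is in the domain of $L_0$ and
\begin{equation}\label{eq:schwarz}
 \<\pi(k)^*\Omega,\Theta(f)\pi(k)^*\Omega\>=\frac c{12\pi}\int f\,\frac{u_k''}{u_k}\,dx .
\end{equation}
Moreover $\Theta(v^2)\ge-\frac c{12\pi}\int(v')^2dx$ for real $v\in C_c^\infty(\RR)$ \cite{FH}. By \cite{CW}, $\Theta(f)$ is defined and essentially self-adjoint on the domain of $L_0$ whenever the Fourier coefficients of $f$ on the circle satisfy $\|f\|_{3/2}=\sum_m(1+|m|^{3/2})|\hat f_m|<\infty$, and $\|\Theta(f)\xi\|\le C\|f\|_{3/2}\|(1+L_0)\xi\|$.

A {\bf step} on $(0,s)$ is a function $f=v^2$ with $v$ smooth and real, $v=0$ on $(-\infty,0]$ and $v=1$ on $[s,\infty)$. As a vector field on $S^1$ it is $C^1$ and piecewise smooth. Let $f_n(x)=f(x)\chi(x/n)^2$, where $\chi\in C_c^\infty(\RR)$ equals $1$ near $0$. On the circle, $f-f_n$ has $L^1$-norm $O(n^{-3})$ and its second derivative has variation $O(1)$. Hence $\|f-f_n\|_{3/2}\to0$, and $\Theta(f_n)\to\Theta(f)$ in the strong resolvent sense. It follows that \eqref{eq:schwarz} holds for steps, that $e^{it\Theta(f)}$ belongs to $\B(0,\infty)$ and translates $\B(s,\infty)$ by $t\ge0$, and that
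\begin{equation}\label{eq:G}
 G_f=\Theta(f)+\frac c{12\pi}\int(v')^2dx\ \ge0,\qquad \inf_f\omega(G_f)=\frac c{12\pi s}.
\end{equation}

\subsection{Relative entropy}

Let $S(\cdot\|\cdot)$ be Araki's relative entropy. For commuting von Neumann algebras $\A,\B$, the {\bf mutual information} is $I(\A:\B)=S(\omega\|\omega\otimes\omega)$ if $a\otimes b\mapsto\omega(ab)$ extends to a normal state of $\A\bar\otimes\B$, and $\infty$ otherwise. We use monotonicity, martingale convergence, and the chain rule
\[
 S(\psi\|\varphi_1\otimes\varphi_2)=S(\psi_1\|\varphi_1)+S(\psi\|\psi_1\otimes\varphi_2),
\]
where $\psi_1$ is the first marginal of $\psi$ \cite{OP}. For fixed $C$, the function $S(\cdot\|\varphi)$ is norm continuous on the states dominated by $C\varphi$ \cite[Theorem 3.7]{Araki}. A state of $M_n\otimes\B$ with second marginal $\varphi$ is dominated by $n^2\,\mathrm{tr}\otimes\varphi$, where $\mathrm{tr}$ is the normalized trace.

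The {\bf fidelity} of two states, realized by vectors $\xi_1,\xi_2$ in two representations, is the maximum of $|\<\xi_2,z\xi_1\>|$ over the contractive intertwiners $z$. It does not depend on the realizations, is norm continuous, and increases under restriction \cite{Uhlmann,Alberti}. Its square is at most the inner product of the representing vectors in the natural cone \cite{Raggio}.

A vector $\Psi$ has {\bf finite energy} if $\<\Psi,P\Psi\>=\|P^{1/2}\Psi\|^2$ is finite.

\begin{theorem}[Ceyhan--Faulkner]\label{th:CF}
Consider an HSMI, not necessarily ergodic. Let $\psi$ be a state of $\M$ with $S(\psi\|\omega)<\infty$ which is induced by a vector of finite energy. Put $S(s)=S(\psi|_{\M_s}\|\omega|_{\M_s})$ for $s\ge0$. Then $S$ is Lipschitz, and $\psi$ is induced by a finite energy vector $\Psi$ with the following property. Suppose $S$ is differentiable at $s>0$, and put $E_0=-S'(s)/2\pi$. For $t\in\RR$ there are partial isometries $w_t\in\M_s$ and $w_t'\in\M_s'$, whose initial projections fix $\Psi$, such that
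\[
 \<w_t'\Psi,Pw_t'\Psi\>=E_0+e^{-2\pi t}\bigl(\<\Psi,P\Psi\>-E_0\bigr)=e^{-2\pi t}\<w_t\Psi,Pw_t\Psi\>.
\]
\end{theorem}

This is \cite[Lemmas 1--3 and Corollary 1]{CF}. The vector $\Psi$ lies in the natural cone of $\M$, and $w_t,w_t'$ are Connes cocycles. The second equality follows from the relation $w_t'\Psi=\Delta_{\M_s}^{-it}w_t\Psi$ given there.

\section{Entropy of half-sided modular inclusions}\label{entropy}

The {\bf entropy of an HSMI} is defined by \eqref{eq:h}. Our second entropy depends only on $(\M,\Omega)$. A {\bf filtration} is an increasing family $(\F_\lambda)_{\lambda>1}$ of infinite subfactors of $\M'$ which generates $\M'$ and satisfies $\Delta^{it}\F_\lambda\Delta^{-it}\subset\F_{e^{2\pi|t|}\lambda}$. We put
\[
 h(\M,\Omega)=\inf_{(\F_\lambda)}\ \liminf_{\lambda\to\infty}\frac{I(\F_\lambda:\M)}{2\log\lambda}.
\]
Conjugation by $J$ shows that $h(\M',\Omega)=h(\M,\Omega)$.

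\begin{lemma}\label{lm:ssa}
Let $\R\subset\F\subset\M'$, where $\R$ is a finite dimensional subfactor and $I(\F:\M)<\infty$. For $0\le s<t$,
\[
 I(\R:\M_s)-I(\R:\M_t)\le I(\F:\M_s)-I(\F:\M_t).
\]
\end{lemma}
\begin{proof}
Write $\F=\R\otimes\Q$. Applying the chain rule in two ways on $\R\otimes\Q\bar\otimes\M_s$ gives
\[
 I(\F:\M_s)-I(\R:\M_s)=I(\R\vee\M_s:\Q)-I(\R:\Q).
\]
The right side decreases with $s$.
\end{proof}

\begin{theorem}\label{th:KS}
If $h(\M,\Omega)<\infty$, then $\M$ is hyperfinite, and every HSMI $(\N\subset\M,\Omega)$ satisfies $h(\N\subset\M)\le h(\M,\Omega)$.
\end{theorem}
\begin{proof}
Take a filtration with finite lower limit, so that all $I(\F_\lambda:\M)$ are finite. As $\Omega$ is cyclic, $x\otimes y\mapsto xy$ extends to a normal representation of the type III factor $\F_\lambda\bar\otimes\M$. It is unitarily equivalent to the defining one, so there is a type I factor between $\M$ and $\F_\lambda'$. A cluster point, as $\lambda\to\infty$, of norm one projections onto these type I factors is a norm one projection onto $\bigcap\F_\lambda'=\M$. Hence $\M$ is hyperfinite \cite{Connes}.

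Let $\R$ be a finite dimensional subfactor of some $\F_{\lambda_0}$, and let $\lambda\ge2^k\lambda_0$. For $|j|\le k$ we have $\Ad D(2^j)(\R)\subset\F_\lambda$, so Lemma \ref{lm:ssa} gives
\[
 I(\R:\M_1)-I(\R:\M_2)\le I(\F_\lambda:\M_{2^j})-I(\F_\lambda:\M_{2^{j+1}}).
\]
Summing over $j$, the left side is at most $I(\F_\lambda:\M)/(2k+1)$. Taking $k$ maximal and letting $\lambda\to\infty$ gives the required bound for this $\R$.

An arbitrary finite dimensional subfactor of $\M'$ is conjugate to a subfactor of $\F_2$ by a unitary of $\M'$. This unitary is a strong limit of unitaries in $\bigcup\F_\lambda$. Norm continuity of the relative entropy on dominated states concludes the proof.
\end{proof}

We now relate entropy to energy. On $M_n\otimes\M_s$ we write $\alpha_a$ for $\id\otimes\alpha_a$. A {\bf model} of a normal state $\varphi$ of $M_n\otimes\M_s$ consists of a normal representation, a unit vector $\Phi$ inducing $\varphi$, and an operator $G\ge0$ such that $e^{iaG}$ implements $\alpha_a$ for $a\ge0$. Its energy is $\<\Phi,G\Phi\>$. We write $\|x\|_\varphi=\varphi(x^*x)^{1/2}$.

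\begin{lemma}\label{lm:passive}
Let $\varphi$ have a model of energy at most $E$. For $w\in M_n\otimes\M_s$ put $x_a=w^*\alpha_a(w)$. Then for all $b>0$
\begin{equation}\label{eq:passive}
 \int_0^b\Bigl(\im\varphi(x_a)+aE+\sqrt{2aE}\,\|x_a^*-1\|_\varphi\Bigr)da\ge0 .
\end{equation}
In particular, if $\im\varphi(x_a)=aE_1+o(a)$ and $\|x_a^*-1\|_\varphi=o(\sqrt a)$ as $a\to0$, then $E+E_1\ge0$.
\end{lemma}
\begin{proof}
We have
\begin{equation}\label{eq:expand}
 \<w\Phi,e^{iaG}w\Phi\>=\varphi(x_a)+\<\Phi,(e^{iaG}-1)\Phi\>+\<(x_a^*-1)\Phi,(e^{iaG}-1)\Phi\>.
\end{equation}
The imaginary part of the left side has a nonnegative integral over $[0,b]$, because $\int_0^b\sin(ap)\,da\ge0$ for $p\ge0$. Now use $\sin y\le y$ and $|e^{iy}-1|^2\le2y$ for $y\ge0$.
\end{proof}

\begin{lemma}\label{lm:ant}
Let $\psi$ be a state of $M_n\otimes\M$ which is dominated by a multiple of $\mathrm{tr}\otimes\omega$ and induced by a finite energy vector of $\CC^n\otimes\H$. Let $S(s)$ be its relative entropy with respect to $\mathrm{tr}\otimes\omega$ on $M_n\otimes\M_s$. Then $S$ is Lipschitz, and for almost every $s>0$ the number $-S'(s)/2\pi$ is the infimum of the energies of all models of $\psi|_{M_n\otimes\M_s}$.
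\end{lemma}
\begin{proof}
Apply Theorem \ref{th:CF} to the HSMI $M_n\otimes\N\subset M_n\otimes\M$ in the GNS representation of $\mathrm{tr}\otimes\omega$. The vectors $w_t'\Psi$ give models whose energies tend to $E_0$ as $t\to\infty$.

For the converse take $w=w_t$. By dominated convergence, a finite energy vector $\xi$ satisfies $\|(T(a)-1)\xi\|=o(\sqrt a)$ and $\im\<\xi,T(a)\xi\>=a\<\xi,P\xi\>+o(a)$. Since $w^*w\Psi=\Psi$,
\[
 \|(x_a^*-1)\Psi\|\le\|(T(-a)-1)w\Psi\|+\|(T(a)-1)\Psi\|=o(\sqrt a).
\]
So \eqref{eq:expand}, with $\Psi$ and $P$ in place of $\Phi$ and $G$, gives $\im\psi(x_a)=aE_1+o(a)$, where
\[
 E_1=\<w\Psi,Pw\Psi\>-\<\Psi,P\Psi\>=(e^{2\pi t}-1)E_0 .
\]
By Lemma \ref{lm:passive}, every model has energy at least $-E_1$. Let $t\to-\infty$.
\end{proof}

\begin{proposition}\label{pr:energy}
{\rm(i)} Let $\kappa\ge0$. Suppose that for all $s,\varepsilon>0$ there is $G\ge0$, affiliated with $\M$, such that $e^{iaG}$ implements $\alpha_a$ on $\M_s$ for $a\ge0$ and $\omega(G)\le\frac\kappa{2\pi s}+\varepsilon$. Then for every finite dimensional subfactor $\R\subset\M'$ and $0<s<t$,
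\[
 I(\R:\M_s)-I(\R:\M_t)\le\kappa\log(t/s).
\]
{\rm(ii)} Let $\M$ be hyperfinite and $h(\N\subset\M)<2\pi E<\infty$. There are an increasing sequence of finite dimensional subfactors $\R_j$ generating $\M'$, and normal states $\varphi_j$ of $\R_j\vee\M_1$, such that $\|\varphi_j-\omega\|\to0$ and each $\varphi_j$ has a model of energy at most $E$.
\end{proposition}
\begin{proof}
Let $\R\cong M_n$ have matrix units $e_{ik}$, and let $(\epsilon_i)$ be the standard basis of $\CC^n$. The state $\omega$ of $\R\vee\M\cong M_n\otimes\M$ is induced by $\sum_i\epsilon_i\otimes e_{1i}\Omega$. For a smooth probability density $\chi$ with compact support in $(0,\infty)$, put $y_i=\int\chi(a)\alpha_{-a}(e_{1i})\,da\in\M'$. Then $\sum y_i^*y_i\le1$, and $\Xi=\sum_i\epsilon_i\otimes y_i\Omega$ has finite energy.

Lemma \ref{lm:ant} applies to the state $\psi$ of $\Xi/\|\Xi\|$. As $\chi$ concentrates at $0$, we have $\|\Xi\|\to1$ and $\psi\to\omega$ in norm, with uniform domination. Hence $S(s)-S(t)\to I(\R:\M_s)-I(\R:\M_t)$.

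(i) Since $G$ commutes with the $y_i$, the vector $\Xi/\|\Xi\|$ and the operator $1\otimes G$ form a model on $M_n\otimes\M_s$ of energy at most $\omega(G)/\|\Xi\|^2$. So $-S'(s)\le\kappa/(s\|\Xi\|^2)$ almost everywhere. Integrate and pass to the limit.

(ii) Write $h=h(\N\subset\M)$ and take any increasing generating sequence $\R_j$. For each $j$ choose $\psi_j$ as above, with $\|\psi_j-\omega\|\le1/j$ and $S(1)-S(2)\le(h+1/j)\log2$. By Lemma \ref{lm:ant} there is $s_j\in[1,2]$ such that $\psi_j$ has a model on $\R_j\vee\M_{s_j}$ of energy at most $(h+2/j)/(2\pi s_j)$.

Pass to a subsequence along which $s_j$ converges, and take $s$ slightly larger than the limit. Restrict to $\R_j\vee\M_s$ and conjugate everything by $D(1/s)$. This multiplies the energies by $s$, and leaves them below $E$ for large $j$.
\end{proof}

We say that an HSMI satisfies the {\bf overlap condition} if there is $E<\infty$ such that for each $\delta>0$ one can find $z\in\M$ with
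\begin{equation}\label{eq:overlap}
 \|z\|\le1,\qquad zy=\alpha_\delta(y)z\quad(y\in\N),\qquad \omega(z)\ge1-E\delta .
\end{equation}

\begin{theorem}\label{th:nontrivial}
An HSMI of hyperfinite factors with finite entropy satisfies the overlap condition. An HSMI which satisfies the overlap condition is not singular. In particular, if $h(\M,\Omega)<\infty$, no HSMI $(\N\subset\M,\Omega)$ is singular.
\end{theorem}
\begin{proof}
Take $\R_j,\varphi_j,E$ from Proposition \ref{pr:energy}(ii). In a model of $\varphi_j$, the vectors $\Phi$ and $e^{-i\delta G}\Phi$ induce $\varphi_j$ and $\varphi_j\circ\alpha_\delta$. The fidelity of these states is therefore at least $1-E\delta$. Restricting to $\R_m\vee\M_1$ and letting $j\to\infty$, we get the same bound for $\omega$ and $\omega\circ(\id\otimes\alpha_\delta)$. Both are realized by $\Omega$, in the representations $r\otimes y\mapsto ry$ and $r\otimes y\mapsto r\alpha_\delta(y)$. So there is $z_m\in\R_m'$ satisfying \eqref{eq:overlap}. A weak cluster point of the $z_m$ lies in $\M$.

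Now let the overlap condition hold, and take a nonzero $z$ as in \eqref{eq:overlap}. Suppose that the HSMI is singular. By covariance every $\C(a,b)$ is trivial. As $z^*z\in\C(0,1)$ and $zz^*\in\C(0,1+\delta)$, the operator $z$ is a multiple of a unitary $V$.

For $t\ge0$, both $V$ and $\alpha_t(V)$ implement $\alpha_\delta$ on $\M_{1+t}$, so $V^*\alpha_t(V)\in\C(0,1+t)$ is a scalar. Thus $V\Omega$ is an eigenvector of $P$. The eigenvalue is $0$, because dilations rescale $P$ and $\H$ is separable. Hence $V=\alpha_1(V)\in\M_1$ and $\M_{1+\delta}=V\M_1V^*=\M_1$. By covariance $\N=\M$, a contradiction.
\end{proof}

\section{Diffeomorphism covariance of the relative commutant}\label{diffeo}

Throughout this section the HSMI is ergodic and satisfies the overlap condition. Hyperfiniteness is not needed. By Theorem \ref{th:nontrivial}, we have the nontrivial net $\C$ of Section \ref{hsmi}.

\subsection{Connectors}

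Let $a<b$ and $a<b+\delta$. A {\bf connector} of type $(a,b,\delta)$ is a unitary $V\in\M_a$ which implements $\alpha_\delta$ on $\M_b$. Two connectors of the same type differ by a unitary of $\C(a,b)$. A connector of type $(a,b+\delta,\delta')$ times one of type $(a,b,\delta)$ has type $(a,b,\delta+\delta')$. Adjoints, translates and dilates of connectors are connectors.

\begin{lemma}\label{lm:connector}
Connectors of every type $(a,b,\delta)$ exist, and they belong to $\C(a,\infty)$. There is a constant $C$ such that for $|\delta|\le(b-a)/2$ one can choose $V$ with $\omega(V)\ge1-C|\delta|/(b-a)$.
\end{lemma}
\begin{proof}
By the preceding remarks it suffices to treat the type $(0,1,\delta)$ with $\delta>0$ small. Take $z$ as in \eqref{eq:overlap}, with polar part $v$. The projections $v^*v$ and $vv^*$ lie in the type III factors $\C(0,1)$ and $\C(0,1+\delta)$. They are thus the range projections of isometries $v_1,v_2$ of these factors, and $V=v_2^*vv_1$ is a connector. As $V^*z$ is a contraction in $\C(0,1)$, the Russo--Dye theorem allows us to change $V$ by a unitary of $\C(0,1)$ so that $\omega(V)\ge1-(E+1)\delta>0$.

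The algebra $\C(0,\infty)$ is invariant under the modular group, so there is an $\omega$-preserving conditional expectation $\mathcal E$ of $\M$ onto it. It is given by the projection onto $\H_0$, and hence commutes with $\alpha_t$ for $t\ge0$. With $y_t=V^*\alpha_t(V)\in\C(0,1+t)$ we have $\alpha_t(V)=Vy_t$ and $\alpha_t(\mathcal E(V))=\mathcal E(V)y_t$. So $\mathcal E(V)V^*$ is translation invariant, and by ergodicity it is a scalar. Since $\omega(V)\ne0$, this scalar is $1$.
\end{proof}

From now on we work on $\H_0$. Connectors with $\omega(V)\to1$ tend strongly to $1$, because $\Omega$ is cyclic for $\C(-\infty,a)$. By the product rule, connectors of types $(a,b,\delta_n)$ with $\delta_n\to\delta>a-b$ can be chosen to converge strongly to a connector.

\subsection{Piecewise M\"obius maps}

Let $\P$ be the group of orientation preserving $C^1$ diffeomorphisms of $S^1$ which are M\"obius between finitely many {\bf breaks}. In the coordinate $x$, a map $k$ is of this kind exactly when $u_k$ is positive, continuous and piecewise affine. The {\bf strength} of a break is $q_k(x)=(u_k'(x+)-u_k'(x-))/u_k(x)$. One has
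\begin{equation}\label{eq:chain}
 u_{gk}=(u_g\circ k)\,u_k,\qquad q_{gk}(x)=q_k(x)+k'(x)\,q_g(k(x)).
\end{equation}
Let $\tau_\delta$ be the translation by $\delta$. On the interval $(a,b)'$, which contains $\infty$, let $\tau_\delta^+$ be the map which is the identity for $x<a$ and $\tau_\delta$ for $x>b$. For $\delta\neq0$ it has one break, at $\infty$.

\begin{lemma}\label{lm:beta}
There are isomorphisms $\beta_k:\C(I)\to\C(kI)$, for all $k\in\P$ and all intervals $I$, which depend only on $k|_I$ and are compatible with restriction, composition and reflections. If $k|_I=m\in\mob$, then $\beta_k=\Ad U(m)$. If $k=\tau_\delta^+$ on $I=(a,b)'$, then $\beta_k=\Ad V$ for any connector $V$ of type $(a,b,\delta)$.
\end{lemma}
\begin{proof}
Let $V$ have type $(a,b,\delta)$, and let $a_1\le a$ and $b_1\ge b$. On $\H$, $\Ad V$ preserves $\M_{a_1}$ and maps $\M_{b_1}$ onto $\M_{b_1+\delta}$. Hence it maps $\C(a_1,b_1)$ onto $\C(a_1,b_1+\delta)$. By Haag duality, $\Ad V$ maps $\C(I)$ onto $\C(\tau_\delta^+I)$ for all intervals $I\subset(a,b)'$. Its restriction to $\C((a,b)')$ does not depend on the choice of $V$.

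A map between intervals with at most one break has the form $m_1\tau_\delta^+m_2$ with $m_i\in\mob$. We assign to it $\Ad(U(m_1)VU(m_2))$. If there is a break, two such presentations differ by an affine conjugation of $\tau_\delta^+$, so the assignment is well defined. By the product rule for connectors, it respects composition on a sufficiently small neighbourhood of each point. It respects the reflection $x\mapsto-x$, because $T(\delta)JVJ$ is a connector with the same $\delta$. Hence it respects all reflections.

Next we factor an arbitrary $k|_I$ into maps between intervals with at most one break each. We may assume that $\bar I$ and $k\bar I$ lie in $\RR$. Then $u_k$ is a positive solution of $u''=qu$, where $q=\sum_{x\in I}q_k(x)\delta_x$. Delete the negative masses of $q$ one at a time, and then the positive ones. Each intermediate potential dominates $q$ or $0$, so by Sturm comparison its equation has a positive solution $u_j$ on $\bar I$. The maps $k_j=\int u_j^{-2}$ embed $\bar I$ into $\RR$, and $k_jk_{j+1}^{-1}$ has one break by \eqref{eq:chain}. The last $k_j$ is M\"obius.

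Composing the corresponding isomorphisms defines $\beta_k$ on $\C(I)$. Near each point it agrees with the isomorphism already assigned to $k$. By additivity, it is independent of the factorization and has the stated properties.
\end{proof}

We call $k\in\P$ {\bf implementable} if there is a unitary $\pi(k)$ on $\H_0$ with $\Ad\pi(k)=\beta_k$ on every $\C(I)$. It is enough to check this on an open covering of $S^1$. By irreducibility, $\pi(k)$ is unique up to a phase. The implementable maps form a group containing $\mob$, and $\pi(k)\in\C(I)$ if $k$ is the identity on $I'$. Put
\[
 d(k)=\min_{|\zeta|=1}\|\zeta\pi(k)\Omega-\Omega\|=\bigl(2-2|\omega(\pi(k))|\bigr)^{1/2}.
\]
Then $d(gk)\le d(g)+d(k)$ and $d(k^{-1})=d(k)$. Moreover $d$ is invariant under multiplication by $\mob$ on either side.

The next argument follows the method of \cite{DFK}, in which a global symmetry is written as a product of local unitaries.

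\begin{lemma}\label{lm:normal}
The map $kmk^{-1}$ is implementable for all $k\in\P$ and $m\in\mob$.
\end{lemma}
\begin{proof}
The conjugates of the $\tau_t$ with $0<t<1$ generate $\mob$, and $k$ is arbitrary, so we may take $m=\tau_t$. Let $V\in\C(0,\infty)$ be a connector of type $(0,1,t)$. Then $\bar V=V^*T(t)$ lies in $\C(-\infty,1)$ by duality. Put $W=\beta_k(V)\beta_k(\bar V)$.

Let $x$ belong to $\C(-3,3)$ or to $\C((-2,2)')$. In either case $x$ and $\bar V$ lie in the algebra of a common interval. The operator $\bar Vx\bar V^*$ belongs to $\C(-3+t,3)$ or to $\C((-2+t,2)')$, so it and $V$ also lie in the algebra of a common interval. Therefore
\[
 W\beta_k(x)W^*=\beta_k(V\bar Vx\bar V^*V^*)=\beta_k(\alpha_t(x)).
\]
Thus $W$ implements $k\tau_tk^{-1}$ on two intervals which cover $S^1$.
\end{proof}

A {\bf tent} with vertices $x_0<x_1<x_2$ is a map $k\in\P$ which is the identity on $(-\infty,x_0]$, such that $u_k=1$ on $[x_2,\infty)$ and $u_k$ is affine between consecutive vertices. Its {\bf height} is $u_k(x_1)-1$, and its {\bf size} is $|q_k(x_1)|(x_2-x_0)$. If the size is small, it bounds the modulus of the height. The tent is {\bf symmetric} if $x_1$ is the midpoint of $[x_0,x_2]$. Up to M\"obius maps, tents are the elementary diamond shears of \cite{SWW}.

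\begin{lemma}\label{lm:symmetric}
A symmetric tent $k$ of height $\eta$ with $|\eta|\le1/3$ is implementable, and $d(k)\le C\sqrt{|\eta|}$.
\end{lemma}
\begin{proof}
We may take the vertices to be $0,\frac12,1$. Put $e^t=1+\eta$ and $\gamma_t(x)=e^tk(x)$. Then $\gamma_t$ fixes $0,\frac12,1,\infty$ and is M\"obius on the four arcs between them. Its multiplier is $e^t$ at $0$ and $1$, and $e^{-t}$ at $\frac12$ and $\infty$. These conditions define a one-parameter group.

The M\"obius map $R(x)=1/(2-2x)$ permutes the four points cyclically, so $R\gamma_tR^{-1}=\gamma_{-t}$. Hence $\gamma_t=(\gamma_{t/2}R\gamma_{t/2}^{-1})R^{-1}$, which is implementable by Lemma \ref{lm:normal}.

Let $I=(0,1)'$, and let $W$ be the standard implementation of the automorphism $\beta_{\gamma_t}$ of $\C(I)$. It commutes with the modular conjugation of $\C(I)$, which acts as the reflection $x\mapsto x/(2x-1)$. This reflection commutes with $\gamma_t$, so $W$ also implements $\beta_{\gamma_t}$ on $\C(I')$. Since $\C(I)\vee\C(I')$ is irreducible, $W=\pi(\gamma_t)$ up to a phase.

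On $I$ we have $k=\tau_\delta^+$ with $\delta=-\eta/(1+\eta)$. Thus $W^*\Omega$ is the natural cone representative of the state of $\C(I)$ induced by $V^*\Omega$, where $V$ has type $(0,1,\delta)$. The fidelity of this state with $\omega$ is at least $|\omega(V)|$, so $\omega(W)\ge|\omega(V)|^2$. Now apply Lemma \ref{lm:connector}.
\end{proof}

\begin{lemma}\label{lm:tent}
A tent $k$ of sufficiently small size $r$ is implementable, and $d(k)\le C\sqrt r$.
\end{lemma}
\begin{proof}
Let $g_1$ be the symmetric tent on $[x_0,x_2]$ such that $u_{g_1}=u_k$ on a half of this interval which does not contain $x_1$ in its interior. Its height has modulus at most $r$. By \eqref{eq:chain}, $k_1=kg_1^{-1}$ is the identity or a tent based on the image of the other half. In the latter case its middle strength is $q_k(x_1)/g_1'(x_1)$, and its size is at most $\frac r2\bigl(\frac{1+r}{1-r}\bigr)^2\le\frac23r$.

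Repeating this, we write $k=k_np_n$ with $p_n=g_n\cdots g_1$. Lemma \ref{lm:symmetric} gives $d(p_n)\le C\sqrt r$ for all $n$. The strengths of the tents $k_n$ stay bounded because the heights are summable. So $p_n\to k$ in $C^1$, with a bounded number of breaks of bounded strength. Pass to a subsequence along which their positions and strengths converge.

On a sufficiently small neighbourhood $I$ of any given point, $p_n$ is then a product of a M\"obius map and a fixed number of maps $m\tau_\delta^+m^{-1}$, all with convergent parameters. The limits form a factorization of $k|_I$. The corresponding unitaries can be chosen to converge strongly. Hence $\beta_{p_n}(x)\to\beta_k(x)$ $*$-strongly for $x\in\C(I)$.

Normalize the phases by $\omega(\pi(p_n))\ge0$, and let $W$ be a weak cluster point of $\pi(p_n)$. Then $Wx=\beta_k(x)W$ for these $x$, and $\omega(W)\ge1-C^2r/2>0$. By irreducibility $W^*W$ and $WW^*$ are scalars. So $W/\|W\|$ implements $k$, and the estimate follows from $\|W\|\le1$.
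\end{proof}

\begin{proposition}\label{pr:block}
Every $k\in\P$ is implementable. For each $n$ there are $r_n,C_n>0$ with the following property. If $u_k=1$ outside an interval of length $\ell$, if $k$ has at most $n$ breaks in $\RR$, and if $r=\ell\sum_{x\in\RR}|q_k(x)|\le r_n$, then $d(k)\le C_n\sqrt r$.
\end{proposition}
\begin{proof}
We begin with a map $k$ as in the second statement, and may take the interval to be $[0,1]$. If there are fewer than three breaks in $\RR$, then $u_k=1$ and $k$ is a translation. Otherwise let $x_0<x_1$ be the first two breaks, and let $g$ be the tent with vertices $x_0,x_1,2$ such that $u_g=u_k$ on $[x_0,x_1]$. It has size $O(r)$.

By \eqref{eq:chain}, passing to $kg^{-1}$ removes the first break and adds at most one, at $g(2)$. The total strength remains $O(r)$, and the breaks move by $O(r)$. Repeat with $g(2)$ in place of $2$. After at most $n$ steps a translation remains. Lemma \ref{lm:tent} now gives implementability and the estimate.

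A general $k\in\P$ can be composed with a M\"obius map so that $u_k=1$ near $\pm\infty$. The functions $1+t(u_k-1)$, $0\le t\le1$, define a path from a translation to $k$. Sufficiently small increments of this path are of the kind just treated.
\end{proof}

\subsection{Passage to smooth maps}

A smooth map is approximated by piecewise M\"obius maps with many breaks. The exponent $\frac12$ in Proposition \ref{pr:block} is borderline for this purpose if one uses only the triangle inequality. Clustering provides the missing gain.

Let $\D$ be the group of orientation preserving, piecewise smooth $C^1$ diffeomorphisms of $S^1$. We write $g_n\Rightarrow g$ if $g_n\to g$ in $C^1$ and the variations of $g_n''$, taken in the angle coordinate, are bounded. This convergence is compatible with products and inverses.

Let $K=[a,b]$. Increasing values and positive derivatives prescribed at $a$ and $b$ are attained by a unique map whose function $u$ is positive, continuous, and affine on each half of $K$. This follows from $\int_a^bu^{-2}=(b-a)/(u(a)u(b))$ for affine $u$. When the data come from $g\in\D$, call this interpolant $g_K$. If $\hat u$ is the affine function agreeing with $u_g$ at $a$ and $b$, then at the midpoint
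\[
 u_{g_K}=\hat u\cdot\frac{\int_K\hat u^{-2}}{\int_Ku_g^{-2}} .
\]
Let $\nu_K$ be the variation of $u_g'$ in the interior of $K$. Then $|u_g'-\hat u'|\le\nu_K$ and $|u_g-\hat u|\le|K|\nu_K$ on $K$, and therefore
\begin{equation}\label{eq:interp}
 |u_{g_K}'-u_g'|\le C\nu_K\quad\text{on }K,
\end{equation}
where $C$ depends only on bounds for $u_g$ and $1/u_g$.

For $g$ supported in $[0,1]$, let $Q_jg\in\P$ be obtained by this interpolation on each of the $4^j$ equal subintervals. By \eqref{eq:interp}, $Q_jg\Rightarrow g$. The variation of $u_{Q_jg}'$ is at most a constant times that of $u_g'$.

\begin{lemma}\label{lm:multiscale}
If $k_n\in\P$ and $k_n\Rightarrow\id$, then $\pi(k_n)\to1$ strongly, for suitable phases.
\end{lemma}
\begin{proof}
Let $k\in\P$ be supported in $[0,1]$. The constants below depend only on bounds for $u_k$, $1/u_k$ and the variation of $u_k'$.

The map $p_j=(Q_jk)^{-1}Q_{j+1}k$ fixes the endpoints of the $4^j$ subintervals $K$, with derivative $1$. It is thus a product of commuting maps $p_K\in\P$ supported in these intervals. Each $p_K$ has at most ten breaks. By \eqref{eq:chain} and \eqref{eq:interp}, their total strength, including that at the endpoints, is at most $C\nu_K$. For all $j$ beyond a constant $j_0$, Proposition \ref{pr:block} gives
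\begin{equation}\label{eq:sum}
 \sum_Kd(p_K)^2\le C4^{-j}\sum_K\nu_K\le C4^{-j}.
\end{equation}

Let $\rho$ be the constant in \eqref{eq:cluster} for the first and third quarters of an interval. If $g_1,g_2$ are supported in two such quarters, then
\[
 d(g_1g_2)^2\le d(g_1)^2+d(g_2)^2+2\rho\,d(g_1)d(g_2)\le(1+\rho)\bigl(d(g_1)^2+d(g_2)^2\bigr).
\]
The same holds for the second and fourth quarters. Label the intervals $K$ by their $j$ digits in base $4$, and sort them into $2^j$ classes according to the parities of the digits. By $j$ applications of the last inequality, the product over one class satisfies $d^2\le(1+\rho)^j\sum d(p_K)^2$, with the sum taken over that class. The triangle and Cauchy--Schwarz inequalities and \eqref{eq:sum} now yield
\[
 d(p_j)^2\le2^j(1+\rho)^j\sum_Kd(p_K)^2\le C\theta^{2j},\qquad\theta=\Bigl(\frac{1+\rho}2\Bigr)^{1/2}<1 .
\]

For fixed $k$, the map $(Q_jk)^{-1}k$ differs from the identity only in the intervals which contain a break of $k$. Proposition \ref{pr:block} shows that $d((Q_jk)^{-1}k)\to0$ as $j\to\infty$. Consequently
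\[
 d(k)\le d(Q_jk)+C\theta^j\qquad(j\ge j_0).
\]
Suppose that the $k_n$ are supported in $[0,1]$. For fixed $j$, the maps $Q_jk_n$ have a bounded number of breaks, with strengths tending to $0$. Hence $d(k_n)\to0$. As $\pi(k_n)\in\C(0,1)$, strong convergence follows.

In general, let $k_n^1$ equal $k_n$ on $[-1,1]$, the identity outside $[-2,2]$, and the interpolant on the two remaining intervals. Then $k_n^1\Rightarrow\id$ and $(k_n^1)^{-1}k_n\Rightarrow\id$. Each of these sequences is supported in a fixed interval, which a M\"obius map carries to $[0,1]$.
\end{proof}

If $\C$ is a conformal net, we say that its stress-energy tensor {\bf generates the translations} if the following holds for each step $f$ on $(0,s)$: the unitary $e^{it\Theta(f)}\in\C(0,\infty)$, regarded as an element of $\M$, implements $\alpha_t$ on all of $\M_s$ for $t\ge0$.

\begin{theorem}\label{th:diffeo}
If an ergodic HSMI satisfies the overlap condition, then $\C$ is a nontrivial conformal net whose stress-energy tensor generates the translations.
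\end{theorem}
\begin{proof}
Each $g\in\D$ is a product of a M\"obius map and maps supported in intervals. So there are $k_n\in\P$ with $k_n\Rightarrow g$. By Lemma \ref{lm:multiscale}, both $\pi(k_n^{-1}k_m)$ and $\pi(k_mk_n^{-1})$ tend to $1$ in the projective unitary group as $n,m\to\infty$. Hence $\pi(k_n)$ converges there. The limit $\pi(g)$ is independent of the sequence, and $\pi$ is a projective representation of $\D$ extending $U$.

If $g_n\Rightarrow\id$ in $\D$, then $\pi(g_n)\to1$. Indeed, as at the end of the last proof we may assume that the $g_n$ are supported in $[0,1]$. Choose $j_n\to\infty$ so fast that $\pi(g_n)^{-1}\pi(Q_{j_n}g_n)\to1$, and note that $Q_{j_n}g_n\Rightarrow\id$. In particular $\pi$ is strongly continuous on the smooth diffeomorphisms.

Covariance passes to the limit, since $\C(I)$ is generated by the algebras of relatively compact subintervals. If $g$ is supported in $[0,1]$, so are the $Q_jg$, and $\pi(g)\in\C(0,1)$. Thus $\C$ is a conformal net.

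Let $f$ be a step on $(0,s)$, with approximants $f_n$ as in Section \ref{conformal}. On the circle $f_n\to f$ in $C^1$, and the variations of $f_n''$ are bounded. Hence $\exp tf_n\Rightarrow\exp tf$, and $e^{it\Theta(f)}=\pi(\exp tf)$ up to a phase. For $t\ge0$, choose $k\in\P$ equal to $\exp tf$ outside $[0,s]$. Then $\pi(k^{-1}\exp tf)\in\C(0,s)$. By Lemma \ref{lm:beta} and duality, $\pi(k)$ differs from a connector of type $(0,s,t)$ by a unitary of $\C(0,s)$. So $e^{it\Theta(f)}$ is itself such a connector.
\end{proof}

\section{Entropy and the central charge}\label{central}

It remains to compute the entropy. The lower bound below measures the energy that can be extracted from $\N$ by using its correlations with $\M'$. This is the mechanism of quantum energy teleportation \cite{Hotta}.

\begin{theorem}\label{th:main}
Let $(\N\subset\M,\Omega)$ be an ergodic HSMI of hyperfinite factors. The following are equivalent.
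\begin{itemize}
\item[{\rm(a)}] The entropy $h(\N\subset\M)$ is finite.
\item[{\rm(b)}] The overlap condition holds.
\item[{\rm(c)}] The relative commutant is a type III$_1$ factor, and $\C$ is a conformal net whose stress-energy tensor generates the translations.
\end{itemize}
In this case the central charge of $\C$ is $c=6\,h(\N\subset\M)$. In particular $6\,h(\N\subset\M)$ always belongs to $\{1-\frac6{m(m+1)}:m\ge3\}\cup[1,\infty]$.
\end{theorem}
\begin{proof}
The implications (a)$\Rightarrow$(b)$\Rightarrow$(c) are Theorems \ref{th:nontrivial} and \ref{th:diffeo}. Assume (c). The operators $G_f$ of \eqref{eq:G} are affiliated with $\C(0,\infty)$, and so define positive operators on $\H$ affiliated with $\M$. Proposition \ref{pr:energy}(i) with $\kappa=c/6$ gives $h(\N\subset\M)\le c/6$. This proves (a).

For the reverse inequality, let $2\pi E>h(\N\subset\M)$ and take $\R_j,\varphi_j$ from Proposition \ref{pr:energy}(ii). Fix a step $f$ on $(0,1)$ and put $V_a=e^{ia\Theta(f)}\in\M$. On $\R_j\vee\M_1$ we have $\Ad V_a=\id\otimes\alpha_a$ for $a\ge0$.

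Apply Lemma \ref{lm:passive} to $\varphi_j$ and let $j\to\infty$. Then \eqref{eq:passive} holds with $\varphi=\omega$ and $x_a=w^*V_awV_a^*$, for every $w\in\bigcup_j\R_j\vee\M_1$. By Kaplansky's theorem and dominated convergence, it holds for all $w$ in $\M'\vee\M_1$, which is the commutant of $\C(0,1)$ on $\H$.

Let $k$ be a compactly supported diffeomorphism of $\RR$ which agrees with some $m\in\mob$ on $[0,1]$. Let $w$ be $\pi(k^{-1}m)$ on $\H_0$ and $1$ on $\H_0^\perp$. It commutes with $\C(0,1)$, and $w\Omega=\pi(k)^*\Omega$ up to a phase. Both $\Omega$ and $w\Omega$ are in the domain of $\Theta(f)$. Therefore
\[
 \|(x_a^*-1)\Omega\|=O(a),\qquad \im\omega(x_a)=a\<w\Omega,\Theta(f)w\Omega\>+o(a).
\]
Write $u=u_k$. Since $u''=0$ on $[0,1]$, formulas \eqref{eq:passive} and \eqref{eq:schwarz} give
\[
 0\le E+\frac c{12\pi}\int_1^\infty\frac{u''}u\,dx
 =E+\frac c{12\pi}\Bigl(-\frac{u'(1)}{u(1)}+\int_1^\infty\Bigl(\frac{u'}u\Bigr)^2dx\Bigr).
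\]
Given $\varepsilon>0$, take $u(x)=(x+\varepsilon)/(1+\varepsilon)$ on $[0,1]$. Extend it smoothly to the right so that it is eventually $1$ and the last integral is less than $\varepsilon$. Extend it to the left as a positive smooth function, eventually $1$, with $\int_\RR(u^{-2}-1)\,dx=0$. This defines an admissible $k$. Letting $\varepsilon\to0$ gives $E\ge c/12\pi$, and hence $h(\N\subset\M)\ge c/6$.
\end{proof}

All the values below $1$ occur, since the Virasoro nets with $c<1$ are strongly additive. If $h(\N\subset\M)<1/6$, then $\C$ is one of the nets classified by Kawahigashi and Longo \cite{KL}.

\section{Applications}\label{applications}

In each of the following cases the hypothesis only serves to bound $h(\M,\Omega)$.

\paragraph{Local algebras of conformal nets.}
Let $\B$ be a nontrivial conformal net with central charge $c$. Its local algebras are hyperfinite \cite{MTW}. The operator $e^{-sL_0}$ is of trace class for all $s>0$, by a recent theorem of Henriques and Tener \cite[Theorem B]{HT}. This implies modular $p$-nuclearity \cite{BDL}, and hence finite mutual information for intervals with disjoint closures \cite{PW}; see also \cite{Xu}. These facts are used only in the next corollary, in which $\N$ need not be the algebra of an interval.

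\begin{corollary}
Let $\M=\B(0,\infty)$. Then $h(\M,\Omega)\le c/6$. No HSMI $(\N\subset\M,\Omega)$ is singular, and each ergodic one gives a conformal net of central charge at most $c$.
\end{corollary}
\begin{proof}
Take $\F_\lambda=\B(-\lambda,-1/\lambda)$. By covariance, $I(\F_\lambda:\M)=I(\B(-1,0):\B(s,\infty))$ with $s=1/(\lambda^2-1)$. Apply Proposition \ref{pr:energy}(i) and \eqref{eq:G} to the geometric translations and to finite dimensional subfactors increasing to $\B(-1,0)$. For $s<1$ we get
\[
 I(\F_\lambda:\M)\le I(\B(-1,0):\B(1,\infty))+\frac c6\log(\lambda^2-1).
\]
Now use Theorems \ref{th:KS}, \ref{th:nontrivial} and \ref{th:main}.
\end{proof}

\paragraph{Nonlocal M\"obius covariant nets.}
Let $\A$ be a nontrivial M\"obius covariant net with unique vacuum in the sense of \cite{DLR}, where locality is not required. Put $\M=\A(0,\infty)$ and $\N=\A(1,\infty)$. This HSMI is ergodic, and $\F_\lambda=\A((-\lambda,-1/\lambda)')'$ is a filtration.

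\begin{corollary}
If $\kappa=\liminf_{\lambda\to\infty}I(\F_\lambda:\M)/\log\lambda$ is finite, then the algebras $\A(a,\infty)\cap\A(b,\infty)'$ form a nontrivial local conformal net of central charge at most $3\kappa$, whose stress-energy tensor generates the translations.
\end{corollary}

\paragraph{Two-dimensional Borchers triples.}
Let $(\M,T,\Omega)$ be a nontrivial two-dimensional Borchers triple with unique vacuum, as in \cite{LTU}. Let $I(r)$ be the mutual information between $\M$ and $\Ad T(0,-r)(\M')$. The modular group acts by boosts \cite{Borchers}, so $\F_\lambda=\Ad T(0,-1/\lambda)(\M')$ is a filtration. Each lightlike translation group which acts nontrivially defines an HSMI.

\begin{corollary}
Suppose that $\kappa=\liminf_{r\to0}I(r)/\log(1/r)$ is finite. Then on each light ray with nontrivial translations there are nontrivial observables localized in arbitrarily short segments. If $\Omega$ is the only vector, up to scalars, fixed by these translations, the observables form a conformal net of central charge at most $3\kappa$, and its stress-energy tensor generates the translations of the wedge algebra along that ray.
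\end{corollary}

\paragraph{Limits of the criterion.}
The singular inclusions of \cite{LTU,LS,CL} violate the overlap condition and have $h(\M,\Omega)=\infty$, by Theorem \ref{th:nontrivial}. Infinite entropy does not by itself imply singularity: an infinite tensor power of a conformal net has infinite entropy and a cyclic relative commutant. Nor does finite entropy imply $\H_0=\H$. For the real free fermion, the relative commutant is the even part of the net \cite{BLM}, and the entropy is $1/12$.

We do not know whether hyperfiniteness can be dropped from the implication (a)$\Rightarrow$(b) of Theorem \ref{th:main}, or whether every number in $[1,\infty)$ is a value of $6h$.

{\small
\begin{thebibliography}{99}
\bibitem{Alberti} P.~M. Alberti, A note on the transition probability over $C^*$-algebras, Lett. Math. Phys. 7 (1983).
\bibitem{Araki} H.~Araki, Relative entropy for states of von Neumann algebras II, Publ. RIMS 13 (1977).
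\bibitem{AZ} H.~Araki, L.~Zsid\'o, Extension of the structure theorem of Borchers and its application to half-sided modular inclusions, Rev. Math. Phys. 17 (2005).
\bibitem{Borchers} H.-J. Borchers, The CPT-theorem in two-dimensional theories of local observables, Commun. Math. Phys. 143 (1992).
\bibitem{BLM} H.~Bostelmann, G.~Lechner, G.~Morsella, Scaling limits of integrable quantum field theories, Rev. Math. Phys. 23 (2011).
\bibitem{BDL} D.~Buchholz, C.~D'Antoni, R.~Longo, Nuclearity and thermal states in conformal field theory, Commun. Math. Phys. 270 (2007).
\bibitem{BDoL} D.~Buchholz, S.~Doplicher, R.~Longo, On Noether's theorem in quantum field theory, Ann. Phys. 170 (1986).
\bibitem{BL} D.~Buchholz, G.~Lechner, Modular nuclearity and localization, Ann. Henri Poincar\'e 5 (2004).
\bibitem{Carpi} S.~Carpi, On the representation theory of Virasoro nets, Commun. Math. Phys. 244 (2004).
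\bibitem{CW} S.~Carpi, M.~Weiner, On the uniqueness of diffeomorphism symmetry in conformal field theory, Commun. Math. Phys. 258 (2005).
\bibitem{CH} H.~Casini, M.~Huerta, A finite entanglement entropy and the $c$-theorem, Phys. Lett. B 600 (2004).
\bibitem{CF} F.~Ceyhan, T.~Faulkner, Recovering the QNEC from the ANEC, Commun. Math. Phys. 377 (2020), arXiv:1812.04683.
\bibitem{Connes} A.~Connes, Classification of injective factors, Ann. of Math. 104 (1976).
\bibitem{CS} A.~Connes, E.~St\o rmer, Entropy for automorphisms of II$_1$ von Neumann algebras, Acta Math. 134 (1975).
\bibitem{CL} R.~Correa da Silva, G.~Lechner, Modular structure and inclusions of twisted Araki--Woods algebras, Commun. Math. Phys. 402 (2023).
\bibitem{DFK} C.~D'Antoni, K.~Fredenhagen, S.~K\"oster, Implementation of conformal covariance by diffeomorphism symmetry, Lett. Math. Phys. 67 (2004).
\bibitem{DLR} C.~D'Antoni, R.~Longo, F.~R\u adulescu, Conformal nets, maximal temperature and models from free probability, J. Operator Theory 45 (2001).
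\bibitem{FH} C.~J. Fewster, S.~Hollands, Quantum energy inequalities in two-dimensional conformal field theory, Rev. Math. Phys. 17 (2005).
\bibitem{FJ} K.~Fredenhagen, M.~J\"or\ss, Conformal Haag--Kastler nets, pointlike localized fields and the existence of operator product expansions, Commun. Math. Phys. 176 (1996).
\bibitem{FQS} D.~Friedan, Z.~Qiu, S.~Shenker, Details of the non-unitarity proof for highest weight representations of the Virasoro algebra, Commun. Math. Phys. 107 (1986).
\bibitem{GLW} D.~Guido, R.~Longo, H.-W. Wiesbrock, Extensions of conformal nets and superselection structures, Commun. Math. Phys. 192 (1998).
\bibitem{HT} A.~G. Henriques, J.~E. Tener, A genus zero functorial CFT associated to the vacuum sector of a conformal net, arXiv:2608.24437.
\bibitem{HL} S.~Hollands, R.~Longo, A new proof of the QNEC, arXiv:2503.04651.
\bibitem{HLW} C.~Holzhey, F.~Larsen, F.~Wilczek, Geometric and renormalized entropy in conformal field theory, Nucl. Phys. B 424 (1994).
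\bibitem{Hotta} M.~Hotta, Quantum measurement information as a key to energy extraction from local vacuums, Phys. Rev. D 78 (2008).
\bibitem{KL} Y.~Kawahigashi, R.~Longo, Classification of local conformal nets. Case $c<1$, Ann. of Math. 160 (2004).
\bibitem{Lechner} G.~Lechner, Construction of quantum field theories with factorizing S-matrices, Commun. Math. Phys. 277 (2008).
\bibitem{LS} G.~Lechner, C.~Scotford, Deformations of half-sided modular inclusions and non-local chiral field theories, arXiv:2111.03172.
\bibitem{LTU} R.~Longo, Y.~Tanimoto, Y.~Ueda, Free products in AQFT, Ann. Inst. Fourier 69 (2019).
\bibitem{LX} R.~Longo, F.~Xu, Relative entropy in CFT, Adv. Math. 337 (2018).
\bibitem{MTW} V.~Morinelli, Y.~Tanimoto, M.~Weiner, Conformal covariance and the split property, Commun. Math. Phys. 357 (2018).
\bibitem{OP} M.~Ohya, D.~Petz, \emph{Quantum Entropy and Its Use}, Springer, 1993.
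\bibitem{PW} L.~Panebianco, B.~Wegener, Modular nuclearity and entanglement measures, arXiv:2110.05823.
\bibitem{Raggio} G.~A. Raggio, Comparison of Uhlmann's transition probability with the one induced by the natural positive cone of von Neumann algebras in standard form, Lett. Math. Phys. 6 (1982).
\bibitem{Rokhlin} V.~A. Rokhlin, Lectures on the entropy theory of measure-preserving transformations, Russian Math. Surveys 22 (1967).
\bibitem{SWW} D.~\v Sari\'c, Y.~Wang, C.~Wolfram, Circle homeomorphisms with square summable diamond shears, Int. Math. Res. Not. (2024).
\bibitem{SW} B.~Schroer, H.-W. Wiesbrock, Modular theory and geometry, Rev. Math. Phys. 12 (2000).
\bibitem{Uhlmann} A.~Uhlmann, The ``transition probability'' in the state space of a $*$-algebra, Rep. Math. Phys. 9 (1976).
\bibitem{Wall} A.~C. Wall, Lower bound on the energy density in classical and quantum field theories, Phys. Rev. Lett. 118 (2017).
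\bibitem{Wiesbrock} H.-W. Wiesbrock, Half-sided modular inclusions of von Neumann algebras, Commun. Math. Phys. 157 (1993).
\bibitem{Xu} F.~Xu, Mutual information and the global index for conformal nets, arXiv:2612.01718.
\end{thebibliography}
}

\end{document}
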